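\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cX}{\mathcal X}\newcommand{\cJ}{\mathcal J}
\newcommand{\sn}{\mathsf n}\newcommand{\sT}{\mathsf T}\newcommand{\sW}{\mathsf W}
\newcommand{\sd}{\mathsf d}\newcommand{\sg}{\mathsf g}\newcommand{\cc}{\mathsf c}
\newcommand{\sL}{\mathsf L}\newcommand{\sh}{\mathsf h}\newcommand{\sk}{\mathsf k}
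\newcommand{\fm}{\mathfrak m}\newcommand{\fv}{\mathfrak v}
\newcommand{\ui}{\mathrm i}\newcommand{\eps}{\varepsilon}\newcommand{\dd}{\,\mathrm d}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title[A Gross--Pitaevskii equation at fixed density]{Derivation of a quasilinear Gross--Pitaevskii equation for Bose gases at fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive a nonlinear Schrödinger equation from the dynamics of bosons with two-body and three-body interactions in the thermodynamic limit. The density, the range and the strength of the interactions stay of order one, and a fixed fraction of the particles lies outside the condensate. The Hamiltonians are finite-range operators with a Jastrow ground state, perturbed by two-body and three-body potentials of Gross--Pitaevskii size and arbitrary sign. For planar flows in elongated boxes, below an explicit density, we prove a norm approximation of the many-body wavefunction and the persistence of Bose--Einstein condensation. The limiting equation is quasilinear. At low density it reduces to the cubic or quintic Gross--Pitaevskii equation.
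\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

This paper derives a nonlinear Schrödinger equation for a Bose gas that is neither dilute nor weakly coupled. The particles interact through two-body and three-body potentials of order one, whose range is comparable to the distance between particles. Condensation is then incomplete, even as $N\to\infty$. We show that the condensate nevertheless persists, and we find its equation of motion. The result concerns a class of Hamiltonians built on an explicit ground state, and flows that depend on one coordinate.

The cubic Gross--Pitaevskii (GP) equation was derived from many-body dynamics by Erd\H os, Schlein and Yau \cite{ESY}. Other proofs and rates are given in \cite{BOS,BS,Pickl}, and a norm approximation in \cite{COS}. For three-body interactions, the quintic equation was obtained for soft scalings in \cite{CH,CP,NS}, and in the GP scaling by Triay and Visconti \cite{TV}, whose paper is our starting point. Large volumes have been treated when the density diverges and the coupling vanishes \cite{DFPP,Ferretti,FK,PPS}, and Euler equations have been derived in dilute limits \cite{CSZ}. In all these works the depletion of the condensate tends to zero.

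Much less is known at fixed density and fixed interaction. Nachtergaele and Yau \cite{NY} derived Euler equations for fermions under an unproved ergodicity assumption. Unconditional results exist for disordered harmonic chains, where the limit is linear \cite{HH}. To our knowledge, no nonlinear dispersive equation has been derived for a continuum Bose gas in this regime.

\subsection{The model}

Let $d\in\{1,2,3\}$, $\T=\R/\Z$ and $\Lambda=(\R/L\Z)\times(\R/\ell\Z)^{d-1}$. For $\bx\in\Lambda$ we write $x=\bx^{(1)}/L\in\T$ for the rescaled first coordinate, and we regard functions on $\T$ as functions on $\Lambda$. Given a positive even function $f$ on $\R^d$, set
\[
V_2=\frac{2\Delta f}{f},\qquad V_3(\bx,\by,\bz)=2\sum_{\rm cyclic}\frac{\nabla f}{f}(\bx-\by)\cdot\frac{\nabla f}{f}(\bx-\bz).
\]
On symmetric functions in $L^2(\Lambda^N)$ we consider
\begin{equation}\label{eq:H}
H_N=\sum_i-\Delta_i+\sum_{i<j}(V_2+L^{-2}W_2)(\bx_i-\bx_j)+\sum_{i<j<k}(V_3+L^{-2}W_3)(\bx_i,\bx_j,\bx_k).
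\end{equation}
If $W_2=W_3=0$, this operator is nonnegative and annihilates the Jastrow function $J_N=\prod_{i<j}f(\bx_i-\bx_j)$. Such Hamiltonians go back to Calogero and Marchioro \cite{CM}; see also \cite{BdC,KKLZ}. The potentials $W_2,W_3$ give each particle an energy of order $L^{-2}$, so the healing length is of the order of the system size, as in the GP regime. Accordingly we study
\begin{equation}\label{eq:schr}
\ui\partial_t\Psi_{N,t}=L^2H_N\Psi_{N,t}.
\end{equation}
Some tuning of the potentials must be expected for a Schrödinger-type limit at fixed density: if the speed of sound were of order one, waves would cross the box in a time $L\ll L^2$.

The limiting equation involves the classical gas with pair potential $u=-2\log f$. Let $\fv=\int_{\R^d}(1-f^2)$. For $e^\lambda<1/\fv$, let $\langle\cdot\rangle_\lambda$ be its infinite-volume Gibbs state at activity $e^\lambda$. We denote by $\rho(\lambda)$ the density, by $w(\lambda)$ the mean of $\sum W_2+\sum W_3$ per unit volume, and we put
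\[
b(\lambda)=\Big\langle\prod_jf(\bx_j)\Big\rangle_\lambda,\qquad \sd=\frac{\rho}{\rho'},\qquad \sg=\frac{w'}{\rho'}.
\]
These functions are smooth and $\rho'>0$; see Appendix~\ref{app:gas}. The \emph{quasilinear Gross--Pitaevskii equation} is
\begin{equation}\label{eq:GP}
\ui\partial_t\varphi=-\sd\,\partial_x^2\varphi+(\sd-1)\frac{(\partial_x\varphi)^2}{\varphi}+\sg\,\varphi ,\qquad \lambda=\log|\varphi|^2 .
\end{equation}
Here and below, $\rho,\rho',b,\sd,\sg,\dots$ are evaluated at $\lambda=\log|\varphi_t(x)|^2$. In terms of $\rho$ and $v=2\Im(\partial_x\varphi/\varphi)$, this is the Euler--Korteweg system with capillarity $\mathsf K(\rho)=\rho/\rho'^2$:
\begin{equation}\label{eq:EK}
\partial_t\rho+\partial_x(\rho v)=0,\qquad \partial_tv+v\partial_xv+2\partial_x\sg=\partial_x\Big(\mathsf K\partial_x^2\rho+\frac12\frac{\mathrm d\mathsf K}{\mathrm d\rho}(\partial_x\rho)^2\Big).
\end{equation}
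It is locally well-posed \cite{BMM}. To a solution we associate the normalised state
\[
\Phi_{N,t}=Z_t^{-1/2}J_N\prod_{j=1}^N\varphi_t(x_j)
\]
and the density fluctuation field
\[
\xi(\zeta)=|\Lambda|^{-1/2}\Big(\sum_j\zeta(x_j)-|\Lambda|\int_\T\rho\,\zeta\Big).
\]
We write $e_m(x)=e^{2\pi\ui mx}$ and $|\xi|_K^2=\sum_{|m|\le K}|\xi(e_m)|^2$. We fix a smooth cutoff $0\le\vartheta\le1$ that equals $1$ on $[0,1]$ and $0$ on $[4,\infty)$.

\subsection{Main result}

\begin{assumption}\label{ass}
The function $f$ is smooth and even, satisfies $0<f\le1$, and equals $1$ outside a ball. The potentials $W_2,W_3$ are real, smooth, of finite range, and invariant under translations and permutations of the particles. The function $\varphi\in C^\infty([0,T]\times\T)$ solves \eqref{eq:GP} and satisfies $0<|\varphi|^2<1/\fv$.
\end{assumption}

\begin{theorem}\label{th:main}
There is an absolute constant $\kappa>0$ such that the following holds under Assumption~\ref{ass}. Let $L\to\infty$ with
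\[
(\log L)^2\le\ell\le L^\kappa,\qquad N=|\Lambda|\int_\T\rho|_{t=0}+O(1).
\]
Let $\Psi_{N,t}$ be normalised solutions of \eqref{eq:schr} with $\|\Psi_{N,0}-\Phi_{N,0}\|\to0$, and let $\gamma_{N,t}$ be their one-particle density matrices, of trace one. Then
\begin{equation}\label{eq:bec}
\sup_{t\le T}\Big\|\gamma_{N,t}-\frac1N|b\varphi_t\rangle\langle b\varphi_t|\Big\|_{\rm HS}\longrightarrow0,
\end{equation}
and $|\Lambda|^{-1}\sum_j\zeta(x_j)\to\int_\T\rho\zeta$ in probability under $|\Psi_{N,t}|^2$, for every $\zeta\in C(\T)$.

Moreover, let $q_t=\sum\hat q_t(m,n)e_m\otimes e_n$ be the $N$-independent kernel of Lemma~\ref{lem:riccati}, and let $\Phi^K_{N,t}$ be the normalisation of
\[
\vartheta\big(K^{-2}|\xi|_K^2\big)\exp\Big(\frac12\sum_{|m|,|n|\le K}\hat q_t(m,n)\xi(e_m)\xi(e_n)\Big)\Phi_{N,t}.
\]
Then
\begin{equation}\label{eq:norm}
\lim_{K\to\infty}\ \limsup_{L\to\infty}\ \sup_{t\le T}\ \inf_{\theta\in\R}\big\|\Psi_{N,t}-e^{\ui\theta}\Phi^K_{N,t}\big\|=0 .
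\end{equation}
\end{theorem}

We comment on the content and the limits of the theorem.
\begin{enumerate}
\item The condensate fraction converges to $\int b^2|\varphi_t|^2/\int\rho$. Since $\rho=e^\lambda\langle\prod_jf(\bx_j)^2\rangle_\lambda$, this number lies strictly between $0$ and $1$ unless $f\equiv1$. The condensate wavefunction is $b\varphi_t$, whose modulus is neither $|\varphi_t|$ nor $\sqrt\rho$.
\item The only restriction on the size of the solution is $\fv|\varphi|^2<1$, which keeps the classical gas away from phase transitions. The time $T$ is arbitrary, and $W_2,W_3$ may be large and attractive.
\item The Mayer expansion gives $\sd=1+\fv|\varphi|^2+O(|\varphi|^4)$ and $\sg=|\varphi|^2\int W_2f^2+O(|\varphi|^4)$. If $W_2=0$, then $\sg=\frac12|\varphi|^4\int_{\R^{2d}}W_3J_3^2+O(|\varphi|^6)$. The cubic and quintic GP equations are thus the low-density forms of \eqref{eq:GP}. At fixed density the correlations renormalise the dispersion as well as the coupling constant.
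\item For $d=1$ the theorem covers every smooth flow in the stated range of densities. For $d=2,3$ all sides of the box diverge and the coefficients are those of the $d$-dimensional gas, but the flow is planar and the box is elongated. Our proof needs $N^{1/2}/L\ll N^{-1/4}$, and it does not cover cubes. Hard cores and zeros of $\varphi$ are not covered either.
\end{enumerate}

\noindent{\bf Organisation of the paper.} Section~\ref{sec:strategy} reduces the theorem to Propositions~\ref{prop:residual} and~\ref{prop:adiabatic}. The first is proved in Section~\ref{sec:fluct}, using an estimate on local fields established in Section~\ref{sec:BG}. The second is proved in Section~\ref{sec:adiabatic}. The two appendices treat the classical gas and the equation for $q_t$.

\section{Notation, strategy and proof of Theorem~\ref{th:main}}\label{sec:strategy}

A macroscopic number of particles is excited, so we cannot use a Grönwall estimate on the number of excitations. Instead we construct an approximate solution in norm. The state $\Phi_{N,t}$ solves \eqref{eq:schr} up to an error of size $N^{1/2}$, which we remove in three steps. Equation \eqref{eq:GP} cancels the part that is linear in the density fluctuations. A Gaussian factor cancels the quadratic part. The rest is the divergence of a small vector field on configuration space, and an adiabatic correction removes it.

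\subsection{Notation and preliminaries}

All estimates are uniform in $t\in[0,T]$, and all limits remain valid along sequences $t_L\to t$. Let $\nu$ be the probability measure on finite sets $\omega\subset\Lambda$ with weights proportional to $\frac1{n!}J_n^2\prod_j|\varphi_t(x_j)|^2\dd\bx_j$, and let $\E$ be its expectation. We write $\E^\mu$ when $\lambda$ is replaced by $\lambda+\mu$, with $|\mu|$ small. Let $\nu_n$ be $\nu$ conditioned on $|\omega|=n$, so that $\nu_N=|\Phi_{N,t}|^2$. The norm of $L^p(\nu_N)$ is denoted by $\|\cdot\|_p$.

We write $X\prec\theta$ if
\[
(\E|X|^p)^{1/p}\le C_pL^{C\kappa}\theta\qquad\text{for all }p<\infty,
\]
where the constant $C$ in the exponent is absolute. We choose $\kappa$ so that the finitely many exponents $C\kappa$ that occur are below $1/100$. Note that $L\le|\Lambda|\prec L$.

We use three random measures on $\Lambda$. The first is $\sn(\zeta)=\sum_j\zeta(\bx_j)$. The second, $\sW$, distributes each term of $\sum W_2+\sum W_3$ equally among its particles. The third is the Irving--Kirkwood stress
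\[
\sT(\zeta)=\sn(\zeta)-\sum_{i<j}\bx_{ij}^{(1)}\,\partial_1u(\bx_{ij})\int_0^1\zeta(\bx_j+r\bx_{ij})\dd r,\qquad\bx_{ij}=\bx_i-\bx_j .
\]
Let $P(\lambda)$ be the mean of $\sT$ per unit volume in $\langle\cdot\rangle_\lambda$, and let $\tau(\zeta)=|\Lambda|^{-1/2}(\sT(\zeta)-|\Lambda|\int_\T P\zeta)$. The next two lemmas are proved in Appendix~\ref{app:gas}.

\begin{lemma}[The classical gas]\label{lem:gas}
We have $P'=\rho$ and $\rho'>0$. Moreover:
\begin{enumerate}
\item[(a)] The number of particles in a unit cube has bounded exponential moments of every order. If $F,G$ depend on the configuration in sets $B,B'$ at distance $r$, then
\[
|\Cov(F,G)|\le C(1+|B|)e^{-cr}(\E|F|^4\,\E|G|^4)^{1/4}.
\]
\item[(b)] Let $F$ depend on a ball of fixed radius around $\bx$ and be bounded by a fixed polynomial in the number of particles there. Then $\partial_\mu^j\E^\mu F=\partial_\mu^j\langle F\rangle_{\lambda(x)+\mu}+O(L^{-1})$ for $j\le2$.
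\item[(c)] Let $F_1,\dots,F_n\prec1$, with $n\le L$, depend on sets each of which is within distance $L^\kappa$ of boundedly many others. Then $\sum_a(F_a-\E F_a)\prec n^{1/2}$.
\end{enumerate}
\end{lemma}

In particular, if $|\zeta|\le1$ is supported in an interval of $\T$ of length $\delta\ge1/L$, then
\begin{equation}\label{eq:linear}
\xi(\zeta),\ \tau(\zeta)\prec\delta^{1/2}.
\end{equation}

\begin{lemma}[Gaussian limit]\label{lem:clt}
Let $n=N+O(1)$. Then $|\Lambda|^{1/2}\nu(|\omega|=n)\to(2\pi\int\rho')^{-1/2}$. Under $\nu_n$, the field $\xi$, tested against finitely many smooth functions, converges in law to $\xi_\infty$, the white noise of variance $\rho'$ conditioned on $\xi_\infty(1)=0$. For real $\zeta$,
\begin{equation}\label{eq:subgauss}
\int e^{\xi(\zeta)}\dd\nu_n\le Ce^{C\|\zeta\|_\infty^2}.
\end{equation}
Finally, let $f_\bx=\prod_jf(\bx-\bx_j)$ and let $g$ be a bounded Lipschitz function of finitely many $\xi(e_m)$. As $L$ and $|\bx-\by|$ tend to infinity,
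\begin{equation}\label{eq:factor}
\int gf_\bx f_\by\dd\nu_n-b(x)b(y)\int g\dd\nu_n\longrightarrow0 .
\end{equation}
\end{lemma}

Since $\nu(|\omega|=N)\ge c/L$, we see by taking $p\ge1/\kappa$ that every bound $X\prec\theta$ also holds under $\nu_N$.

\subsection{Factoring out the Jastrow state}

Let $\nabla=L(\nabla_{\bx_1},\nabla_{\bx_2},\dots)$, let $\nabla^*$ be its adjoint with respect to $\nu$, and set
\[
M=\nabla^*\nabla,\qquad\cD=\partial_t+\sum_jv(x_j)\partial_{x_j}.
\]
These operators preserve the number of particles. By the definition of $\sT$, the vector field that moves each particle by $\zeta(x_j)$ in the first direction satisfies
\begin{equation}\label{eq:virial}
\nabla^*\big(\zeta(x_j)\mathbf e_1\big)_j=-\sT(\partial_x\zeta)-\sn(\zeta\,\partial_x\lambda).
\end{equation}
Together with $P'=\rho$ and the first equation in \eqref{eq:EK}, this gives the exact identities
\begin{equation}\label{eq:Mxi}
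M\xi(\zeta)=-\tau(\partial_x^2\zeta)-\xi(\partial_x\lambda\,\partial_x\zeta),\qquad\cD\xi(\zeta)=\xi(\partial_t\zeta+v\partial_x\zeta).
\end{equation}
Let $s=\log\varphi$, so that $2\partial_xs=\partial_x\lambda+\ui v$. The Leibniz rule yields
\begin{equation}\label{eq:conj}
(L^2H_N-\ui\partial_t)(\Phi_{N,t}G)=\Phi_{N,t}\Big(-\ui\cD+M+R+\frac\ui2\partial_t\log Z_t\Big)G,
\end{equation}
where
\[
R=\sW(1)-\sT(\partial_x^2s)-\sn\big((\partial_xs)^2+\ui\partial_ts\big).
\]
The mean density of $R$ at chemical potential $\lambda+\mu$ is
\[
h(\mu)=w(\lambda+\mu)-P(\lambda+\mu)\partial_x^2s-\rho(\lambda+\mu)\big((\partial_xs)^2+\ui\partial_ts\big).
\]
Equation \eqref{eq:GP} reads $(\partial_xs)^2+\ui\partial_ts=\sg-\sd\,\partial_x^2s$. Therefore
\begin{equation}\label{eq:h}
h'(0)=0,\qquad h''(0)=\rho'\cc,\qquad\text{where}\quad\cc=\sg'-\sd'\,\partial_x^2s .
\end{equation}
The operator $-M$ generates interacting Brownian motions, whose diffusive limit was studied by Spohn \cite{Spohn} and Varadhan \cite{Varadhan}. The cancellation $h'(0)=0$ is the analogue of the one in Yau's relative entropy method \cite{Yau}. In real time, however, there is no entropy dissipation to exploit.

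We also record how the measure moves. By \eqref{eq:virial},
\begin{equation}\label{eq:transport}
\frac{\mathrm d}{\mathrm dt}\int F\dd\nu_N=\int(\cD+I)F\dd\nu_N,\qquad I=\sT(\partial_xv)+\sn(\partial_t\lambda+v\partial_x\lambda)-\partial_t\log Z_t .
\end{equation}
For interacting particles, $\cD\bx_{ij}=L(v(x_i)-v(x_j))\mathbf e_1$ is bounded, and so are its higher $\cD$-derivatives. Thus $\cD^jI+\partial_t^{j+1}\log Z_t$ is a sum of bounded one-body and finite-range two-body terms. The constant $\partial_t^{j+1}\log Z_t$ is a sum of cumulants of order at most $j+1$ of the variables $\sn(\partial_t^i\lambda)$. Since $\int I\dd\nu_N=0$, Lemma~\ref{lem:gas}(c) gives, with $\varpi=L^{0.55}$,
\begin{equation}\label{eq:I}
\cD^jI\prec L^{(j+1)/2}\quad(j\le2),\qquad|\cD^jI|\le C_j(|\omega|^2+\varpi^{j+1})\quad(j\ge3).
\end{equation}
Both \eqref{eq:transport} and \eqref{eq:I} also hold for $\nu$, with its own partition function.

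\subsection{Removing long-range correlations}

Let $\sL=-\sd\,\partial_x^2-(\partial_x\lambda+\ui v)\partial_x$. For a symmetric kernel $q$ on $\T^2$ define
\[
\cR(q)=(\sL_x+\sL_y-\ui\partial_t)q-2\int_\T\rho(z)\,\partial_zq(x,z)\,\partial_zq(z,y)\dd z+\frac{\cc}{\rho'}\,\delta(x-y).
\]
The Riccati equation $\cR(q)=0$ plays the role of the pair excitation equation of \cite{GMM}. Let $\Gamma=\sum_{m\ne0}(2\pi m)^{-2}e_m$, so that $-\Gamma''=\delta-1$, and let $\alpha=-\cc/(2\rho)$. We call $q$ \emph{admissible} if
\[
q(x,y)=\tfrac12(\alpha(x)+\alpha(y))\Gamma(x-y)+q^{\rm reg}(x,y)
\]
with $q^{\rm reg}$ symmetric and smooth in $(t,x,y)$. The delta functions in $\cR(q)$ then cancel. The following lemma is proved in Appendix~\ref{app:riccati}.

\begin{lemma}\label{lem:riccati}
There is a symmetric $q\in C([0,T];L^2(\T^2))$ with $q_0=0$ and $\Re(\sqrt{\rho'}q_t\sqrt{\rho'})\le\frac12-c$ as operators, for some $c>0$, which solves $\cR(q)=0$ in the following sense. For every $\eps>0$ there is an admissible $q^\eps$ with $\|q^\eps-q\|_{L^2}+\|\cR(q^\eps)\|_{L^2}\le\eps$ for all $t$.
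\end{lemma}

For $\tilde q\in L^2(\T^2)$, let $\cQ(\tilde q)=\frac12{:}\xi_\infty^{\otimes2}(\tilde q){:}$ be the centred quadratic form in the Gaussian field. By hypercontractivity, $\|\cQ(\tilde q)\|_{L^p}\le C_p\|\tilde q\|_{L^2}$. Recall that $\E\exp\frac12\sum a_i(g_i^2-1)=\prod(1-a_i)^{-1/2}e^{-a_i/2}$ for independent standard Gaussians $g_i$ and $a_i<1$. With Jensen's and Hölder's inequalities we obtain, for $\tilde q$ in a fixed small $L^2$-neighbourhood of $q_t$,
\begin{equation}\label{eq:gauss}
1\le\|e^{\cQ(\tilde q)}\|_{L^2}\le\|e^{\cQ(\tilde q)}\|_{L^{2+c}}\le C,\qquad\|e^{\cQ(\tilde q)}-e^{\cQ(q_t)}\|_{L^2}\le C\|\tilde q-q_t\|_{L^2}.
\end{equation}

Fix an even $0\le k\in C_c^\infty(\R)$ with $\int k=1$, and let $k_L=Lk(L\,\cdot)$ and $\Gamma_L=k_L*\Gamma$. Let $q_L$ be $q^\eps$ with $\Gamma$ replaced by $\Gamma_L$. We set
\[
Q=\tfrac12\xi^{\otimes2}(q_L)-\tfrac12\E\,\xi_\infty^{\otimes2}(q^\eps),\qquad\Theta=\vartheta\big(r_0^{-2}|\xi|^2_{K_0}\big),\qquad G=\Theta e^Q .
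\]

\begin{proposition}[Main estimate]\label{prop:residual}
Let $\eps$ be small, and choose first $K_0$ and then $r_0$ large. Then $\|G\|_8$ is bounded in $L$, and $Q$ converges in law to $\cQ(q^\eps)$, jointly with $\xi$. There are numbers $\fm_t$ with $R-\fm\prec L^{1/2}$ such that the function $r=(-\ui\cD+M+R-\fm)G$ on $\Lambda^N$ satisfies, for large $L$,
\begin{gather}
r=\nabla^*Y+S,\qquad L^{0.3}\|Y\|_2+\|S\|_2\le C\eps,\label{eq:res1}\\
\|\cD^jr\|_4\le C_{j,\eps}L^{C_0}\varpi^j\qquad(j\ge0).\label{eq:res2}
\end{gather}
The constant $C$ does not depend on $\eps$, and $C_0$ is absolute.
\end{proposition}

Identities involving $\nabla^*$ are understood weakly, against smooth symmetric functions.

\subsection{Removing fast oscillations}

The norm of $r$ may still be of order $N^{1/2}$. We remove it with a regularised resolvent, an idea familiar from adiabatic theorems without a gap \cite{AE}.

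\begin{proposition}[Adiabatic correction]\label{prop:adiabatic}
Let $\eta=L^{0.6}$ and $\chi=(M+\eta)^{-1}r$. For large $L$, and with $C$ independent of $\eps$,
\[
\|\chi\|_2\le C\eps/\eta,\qquad\|(-\ui\cD+M+R-\fm)\chi-r\|_2\le C\eps .
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{th:main}}

Take $r_0$ so large that, in the Gaussian limit, $G$ is within $\eps$ of $e^{\cQ(q^\eps)}$ in $L^2$. By \eqref{eq:gauss} and uniform integrability, for large $L$ we have $\|G-\chi\|_2\ge1/2$ at all times and $\|G-\chi-1\|_2\le C\eps$ at $t=0$. Define
\[
\widetilde\Psi_t=c_t\,(G-\chi)\,\Phi_{N,t},\qquad\ui\partial_tc_t=\Big(\fm_t+\frac\ui2\partial_t\log Z_t\Big)c_t,\quad c_0=1 .
\]
By \eqref{eq:conj} and Proposition~\ref{prop:adiabatic},
\[
\|(L^2H_N-\ui\partial_t)\widetilde\Psi_t\|\le C\eps|c_t|\le2C\eps\|\widetilde\Psi_t\| .
\]
Unitarity and Grönwall's lemma give $|c_t|\le C$ and $\|\Psi_{N,t}-\widetilde\Psi_t\|\le C\eps$.

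Let $G^K$ be the factor in front of $\Phi_{N,t}$ in the definition of $\Phi^K_{N,t}$, with the Gaussian mean subtracted in the exponent. The Fourier truncations of $q_t$ converge in $L^2$ uniformly in $t$, and $\E|\xi_\infty|_K^2\le CK$. Hence \eqref{eq:gauss} gives $\limsup_L\sup_t\|G-G^K\|_2\le C\eps$ for large $K$. So $\Psi_{N,t}$ is within $C\eps$ of a multiple of $\Phi^K_{N,t}$. Both vectors are normalised and $\eps$ is arbitrary, which proves \eqref{eq:norm}.

It now suffices to prove the other two claims for $\Phi^K_{N,t}=g\,\Phi_{N,t}$, where $g$ is a bounded Lipschitz function of finitely many $\xi(e_m)$. The convergence of the density follows from \eqref{eq:linear}. Adding a particle changes $g$ by $O(L^{-1/2})$. Therefore $N$ times the one-particle density matrix of $\Phi^K_{N,t}$ has the kernel
\[
\frac{\nu(|\omega|=N-1)}{\nu(|\omega|=N)}\,\varphi_t(x)\overline{\varphi_t(y)}\int|g|^2f_\bx f_\by\dd\nu_{N-1}+O(L^{-1/2}).
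\]
This kernel is bounded. By Lemma~\ref{lem:clt}, its difference from $b\varphi_t(x)\overline{b\varphi_t(y)}$ tends to zero when $|\bx-\by|\to\infty$. Since $N\ge c|\Lambda|$, this gives \eqref{eq:bec}. \qed

\section{Analysis of fluctuations}\label{sec:fluct}

\subsection{Local fields}

Cut $\Lambda$ along the first coordinate into equal slices $B_a$ of width between $L^\kappa$ and $2L^\kappa$, whose number is a power of two. A function is \emph{local at $a$} if it depends only on the configuration in boundedly many slices around $B_a$. The following Boltzmann--Gibbs principle is proved in Section~\ref{sec:BG}.

\begin{proposition}\label{prop:BG}
Let $F=\sum_aF_a$, where $F_a\prec1$ is local at $a$ and
\[
\partial_\mu\E^\mu F_a|_{\mu=0}\prec L^{-1},\qquad\partial_\mu^2\E^\mu F_a|_{\mu=0}\prec L^{-1/2}.
\]
Then $F-\E F=\nabla^*Y+S$ with $|Y|\prec L^{-1/2}$ and $S\prec L^{-1/2}$.
\end{proposition}

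As a first application, let $\tilde\tau(\zeta)=\tau(\zeta)-\xi(\sd\zeta)$. Because of the prefactor $|\Lambda|^{-1/2}$ and the identity $P'=\sd\rho'$, Lemma~\ref{lem:gas}(b) gives both hypotheses. It also gives $\E\tilde\tau(\zeta)\prec L^{-1/2}$. Hence, uniformly in $|\zeta|\le1$,
\begin{equation}\label{eq:BG1}
\tilde\tau(\zeta)=\nabla^*Y+S,\qquad|Y|,\,S\prec L^{-1/2}.
\end{equation}
We write $X\equiv X'$ if $X-X'=\nabla^*Y+S$ with $|Y|\prec L^{-1/2}$ and $S\prec L^{-1/20}$. We shall use the product rule
\begin{equation}\label{eq:product}
g\,\nabla^*Y=\nabla^*(gY)+Y\cdot\nabla g .
\end{equation}

\subsection{Analysis of the generator}

We say that an $L$-dependent kernel $U$ has \emph{order $-j$} if, for every $A$,
\[
|\hat U(m,n)|\le C_A\langle m+n\rangle^{-A}\langle m\rangle^{-j}\langle m/L\rangle^{-A}.
\]
Its Wiener norm $\sum|\hat U|$ is $O(1)$ if $j=2$ and $O(\log L)$ if $j=1$. If $a$ is smooth and vanishes to order $i'$ on the diagonal, then $a(x,y)\Gamma_L^{(i)}(x-y)$ has order $i-2-i'$. Indeed, multiplication by $e_1(x-y)-1$ is a finite difference on Fourier coefficients.

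\begin{lemma}\label{lem:generator}
Let $\cX=R-\ui\cD Q+MQ-\nabla Q\cdot\nabla Q$. There are kernels $E_L$ of order $-2$, converging to $\cR(q^\eps)$ as distributions, such that
\[
\cX-\E\cX\equiv\tfrac12\big(\xi^{\otimes2}(E_L)-\E\,\xi^{\otimes2}(E_L)\big).
\]
Moreover, $|\nabla Q|\prec1$.
\end{lemma}

\begin{proof}
Since $\E\nabla^*Y=0$, we may ignore additive constants. Write
\[
\partial_x^2q_L=-\alpha(y)k_L(x-y)+U_L,\qquad\partial_x\partial_yq_L|_{x=y}=k_L(0)\alpha+\beta_L .
\]
The kernel $U_L$ has order $-1$, and its derivatives are bounded for $|x-y|\ge C/L$. The function $\beta_L$ is bounded. By \eqref{eq:Mxi},
\begin{equation}\label{eq:MQ}
MQ=F^{\rm loc}-(\tilde\tau\otimes\xi)(U_L)-\xi^{\otimes2}\big(\sd(x)U_L+\partial_x\lambda(x)\,\partial_xq_L\big)-|\Lambda|^{-1}\sn(\beta_L),
\end{equation}
where
\[
F^{\rm loc}=(\tau\otimes\xi)\big(\alpha(y)k_L(x-y)\big)-|\Lambda|^{-1}k_L(0)\,\sn(\alpha).
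\]
By \eqref{eq:linear}, the last term of \eqref{eq:MQ} is equivalent to a constant.

\medskip\noindent\emph{Analysis of $R+F^{\rm loc}$.} Take a smooth partition of unity $(\psi_a)$ on $\T$ adapted to the slices. Define $F_a$ by inserting $\psi_a$ in the test functions of $R$, and by replacing $\alpha$ with $\alpha_a=\psi_a\alpha$ in $F^{\rm loc}$. Since $k_L\le C|\Lambda|$, the function $F_a$ is local at $a$ and $F_a\prec1$.

We split the $\E^\mu$-expectation of the bilinear term into a product of means and a covariance. To compute the covariance, pair \eqref{eq:virial} with $\sn(\zeta_2)$ and extend from $\zeta\otimes\zeta_2$ to smooth kernels $U$:
\[
\Cov^\mu(\sT,\sn)(\partial_xU)+\Cov^\mu(\sn,\sn)(\partial_x\lambda(x)\,U)=-\E^\mu\sn(\partial_yU|_{x=y}).
\]
Choose $U=-\alpha_a(y)\Gamma_L'(x-y)$. Since $\Gamma_L'(0)=0$, we get
\begin{multline*}
\Cov^\mu(\sT,\sn)\big(\alpha_a(y)k_L(x-y)\big)-k_L(0)\E^\mu\sn(\alpha_a)\\
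=\Cov^\mu(\sT(1),\sn(\alpha_a))-\E^\mu\sn(\alpha_a)-\Cov^\mu(\sn,\sn)(\partial_x\lambda(x)\,U).
\end{multline*}
The kernel $U$ is bounded. By Lemma~\ref{lem:gas}(a), the right-hand side and its first two $\mu$-derivatives are $\prec1$. They enter $\E^\mu F_a$ with the factor $|\Lambda|^{-1}$. Applying Lemma~\ref{lem:gas}(b) to the means, we find
\[
\E^\mu F_a=\int_\Lambda\psi_a\Big[h(\mu)+\alpha\big(P(\lambda+\mu)-P(\lambda)\big)\big(\rho(\lambda+\mu)-\rho(\lambda)\big)\Big]
\]
up to an error that is $\prec L^{-1}$ together with two $\mu$-derivatives. By \eqref{eq:h}, the first two derivatives of the bracket at $\mu=0$ are $0$ and $\rho'\cc+2\alpha\rho\rho'=0$. Proposition~\ref{prop:BG} shows that $R+F^{\rm loc}$ is equivalent to a constant.

\medskip\noindent\emph{Analysis of $(\tilde\tau\otimes\xi)(U_L)$.} Let $\delta=L^{-1/10}$. Split $U_L=U^{(1)}+U^{(2)}$ with $U^{(1)}=U_L\,\vartheta(|x-y|^2/\delta^2)$. Both parts have Wiener norm $O(\log L)$.

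For $U^{(1)}$, cut the $y$-axis into intervals of length comparable to $\delta$. In each piece, $x$ is also confined to an interval of length $C\delta$. Expanding $U^{(1)}$ in Fourier series and using \eqref{eq:linear}, we see that each piece is $\prec\delta$. By Lemma~\ref{lem:gas}(c), the centred sum of the pieces is $\prec\delta^{1/2}=L^{-1/20}$.

For $U^{(2)}$ we have $\sum|n||\hat U^{(2)}(m,n)|\le C\|U^{(2)}\|_{C^3}\le C\delta^{-3}$. Apply \eqref{eq:BG1} and \eqref{eq:product} to each term $\tilde\tau(e_m)\xi(e_n)$, using $|\nabla\xi(e_n)|\prec|n|$. This gives $|Y|\prec L^{-1/2}$ and $S\prec\delta^{-3}L^{-1/2}=L^{-1/5}$. Thus $(\tilde\tau\otimes\xi)(U_L)$ is equivalent to a constant.

\medskip\noindent\emph{Analysis of $\nabla Q\cdot\nabla Q$.} With $\Xi(z)=\xi(\partial_zq_L(z,\cdot))$,
\[
\nabla Q\cdot\nabla Q=|\Lambda|^{-1}\sn(\Xi^2)=\int_\T\rho\,\Xi^2+|\Lambda|^{-1/2}\xi(\Xi^2).
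\]
The kernel $\partial_zq_L$ has order $-1$. By Fourier expansion, the last term is $\prec L^{-1/2}$, and $|\nabla Q|\prec1$.

\medskip\noindent\emph{Conclusion.} Computing $\cD Q$ by \eqref{eq:Mxi} and collecting terms, we obtain the claim with
\[
E_L=(\sL_x+\sL_y-\ui\partial_t)q_L-\big(\sd(x)\alpha(y)+\sd(y)\alpha(x)\big)k_L(x-y)-2\int_\T\rho\,\partial_zq_L(x,z)\partial_zq_L(z,y)\dd z .
\]
This converges to $\cR(q^\eps)$ because $-2\sd\alpha=\cc/\rho'$. The last term is a composition of two kernels of order $-1$. In the other terms write $k_L=1-\Gamma_L''$. The coefficient of $\Gamma_L''$ is then $-\frac12(\sd(x)-\sd(y))(\alpha(x)-\alpha(y))$, and that of $\Gamma_L'$ is antisymmetric in $x,y$. Hence $E_L$ has order $-2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:residual}}

A kernel $U$ of order $-2$ satisfies $|\xi^{\otimes2}(U)|\le C\sum_m\langle m\rangle^{-2}|\xi(e_m)|^2$. By \eqref{eq:subgauss}, the Fourier tails of $\xi^{\otimes2}(U)$ are small in every $L^p(\nu_N)$, uniformly in $L$. So $Q$ and $\xi^{\otimes2}(E_L)$ converge in law, jointly with $\xi$. Choose $K_0$ so that $\sum_{|m|>K_0}\langle m\rangle^{-2}$ is small enough. Jensen's inequality and \eqref{eq:subgauss} then show that $e^Q\mathbf 1(|\xi|_{K_0}\le2r_0)$ is bounded in $L^8(\nu_N)$.

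Let $\fm=\E\cX$. Since $\E MQ=0$ and $\cD Q,|\nabla Q|\prec1$, Lemma~\ref{lem:gas}(c) gives $R-\fm\prec L^{1/2}$. We have
\[
r=G(\cX-\E\cX)+e^Q\big(-\ui\cD\Theta+M\Theta-2\nabla Q\cdot\nabla\Theta\big).
\]
Expand the bracket by the chain rule. For $|m|\le K_0$, by \eqref{eq:Mxi}, \eqref{eq:BG1} and Fourier expansion,
\[
(-\ui\cD+M)\xi(e_m)\equiv\xi(\sL e_m),\qquad\nabla Q\cdot\nabla\xi(e_m)\equiv\int_\T\rho\,\Xi\,\partial_xe_m .
\]
Both right-hand sides are of the form $\xi(\zeta)$ with $\zeta$ bounded in $L$. The products $\nabla\xi(e_m)\cdot\nabla\xi(e_n)$ are bounded on $\Lambda^N$. Lemma~\ref{lem:generator}, \eqref{eq:product} and Hölder's inequality now give
\[
r=\nabla^*Y+S_0+\tfrac12G\big(\xi^{\otimes2}(E_L)-\E\,\xi^{\otimes2}(E_L)\big)+e^Q\,\mathbf 1(r_0\le|\xi|_{K_0}\le2r_0)\,\mathcal B .
\]
Here $L^{0.3}\|Y\|_2+\|S_0\|_2\to0$, and all moments of $\mathcal B$ are bounded uniformly in $L$ and $r_0\ge1$.

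In the limit, the means of $\xi^{\otimes2}(E_L)$ under $\nu$ and $\nu_N$ differ by $O(\|\cR(q^\eps)\|_{L^2})$, because the two covariances differ by a rank-one operator. By \eqref{eq:gauss}, the third term therefore has limiting $L^2$-norm at most $C\eps$, with $C$ independent of $\eps$. By \eqref{eq:gauss} and Hölder's inequality, the fourth has limiting norm at most $\eps$ if $r_0$ is large. This proves \eqref{eq:res1}.

We turn to \eqref{eq:res2}. The kernel $(\partial_t+v(x)\partial_x+v(y)\partial_y)^jq_L$ has order $-2$, since each derivative of $\Gamma_L$ comes with a factor that vanishes on the diagonal. Hence $\cD^jQ$ and $\cD^j\xi(e_m)$ are $\prec1$ for every $j$. On $\Lambda^N$, their first two derivatives in the particle positions are bounded by $C_j$ times a fixed power of $L$. By the observation following \eqref{eq:transport}, the same bound holds for $\cD^jR$, and for the coefficients of the iterated commutators of $\cD$ with $M$, which are second-order operators. Finally, by \eqref{eq:transport} and \eqref{eq:I} for $\nu$, the number $\partial_t^j\fm=\E(\cD+I)^j\cX$ is at most $C_j\varpi^j$ times a fixed power of $L$. The Leibniz rule and the $L^8$ bound give \eqref{eq:res2}. \qed

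\section{Estimates on local fields}\label{sec:BG}

We prove Proposition~\ref{prop:BG}. The doubling of blocks follows the idea of the second-order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}. Their argument uses a spectral gap for the conservative dynamics. We have no such bound, and we construct the vector field directly by inserting particles and moving them.

\subsection{Adding a particle}

Fix $z_*$ with $\sup|\varphi|^2<z_*<1/\fv$. In this subsection the activity may be any measurable function $z:\Lambda\to(0,z_*]$. Let $D_\bx G(\omega)=G(\omega\cup\bx)-G(\omega)$ and $\pi_\bx=z(\bx)f_\bx^2\le z_*$. The definition of $\nu$ gives the Georgii--Nguyen--Zessin formula
\begin{equation}\label{eq:GNZ}
\E\sum_{\bx\in\omega}g_\bx(\omega\setminus\bx)=\E\int_\Lambda\pi_\bx\,g_\bx\dd\bx .
\end{equation}
Consider the birth and death generator $\cG F=\int\pi_\by D_\by F\dd\by-\sum_{\by\in\omega}D_\by F(\omega\setminus\by)$. By \eqref{eq:GNZ},
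\begin{equation}\label{eq:dirichlet}
-\E[G\,\cG F]=\E\int_\Lambda\pi_\bx\,D_\bx F\,D_\bx G\dd\bx .
\end{equation}
Let $\delta F(\bx)=\sup_\omega|D_\bx F|$. Let $\mathcal K=\sum_{n\ge0}(z_*(1-f^2))^{*n}$. Since $z_*\fv<1$, this is a finite measure with exponential tails. The following lemma is essentially known \cite{KL,Wu}.

\begin{lemma}\label{lem:poisson}
For bounded $F$ there is a function $\cJ F$ with $-\cG\cJ F=F-\E F$ and $\delta\cJ F\le\mathcal K*\delta F$. Consequently,
\begin{equation}\label{eq:cov}
|\Cov(F,G)|\le\int_\Lambda z\,\delta G\ (\mathcal K*\delta F).
\end{equation}
\end{lemma}

\begin{proof}
The birth rate is bounded, so $\cG$ generates a non-explosive Markov process. Let $F_t=e^{t\cG}F$. A direct computation gives
\[
D_\bx\cG F=(\cG-1)D_\bx F-\int_\Lambda\pi_\by\big(1-f^2(\bx-\by)\big)D_\by F(\omega\cup\bx)\dd\by .
\]
By Duhamel's formula and iteration, $\delta F_t\le e^{-t}\sum_n\frac{t^n}{n!}(z_*(1-f^2))^{*n}*\delta F$. In particular, $|F_t-\E F|\le(|\omega|+\E|\omega|)\sup\delta F_t$ decays exponentially. We set $\cJ F=\int_0^\infty(F_t-\E F)\dd t$. The bound \eqref{eq:cov} follows from \eqref{eq:dirichlet}.
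\end{proof}

\subsection{Localisation into slices}

We return to $z=|\varphi_t|^2$. By Lemma~\ref{lem:gas}(a), $\pi_\bx^{-1}\prec1$. Test functions $G$ are smooth in each sector and grow polynomially in $|\omega|$, as do their gradients. Put $G_\bx(\omega)=\nabla_\bx G(\omega\cup\bx)$. We call a linear functional of $G$ a \emph{flux} if it has the form
\[
\E\int_\Lambda y_\bx\cdot G_\bx\dd\bx,\qquad y_\bx\prec1\ \text{ uniformly in }\bx .
\]
By \eqref{eq:GNZ}, a flux equals $\E[Y\cdot\nabla G]$ with $Y_j=L^{-1}(y_{\bx_j}/\pi_{\bx_j})(\omega\setminus\bx_j)$. Jensen's inequality and \eqref{eq:GNZ} show that, for a union of slices $B$,
\begin{equation}\label{eq:sum}
g_\bx\prec\theta\quad\Longrightarrow\quad|B|^{-1}\sum_{\bx\in\omega\cap B}|g_\bx(\omega\setminus\bx)|\prec\theta .
\end{equation}
Thus $|Y|\prec L^{-1/2}$. We must therefore show that $\Cov(F,G)$ is a flux plus $\E[SG]$, with $S\prec L^{-1/2}$.

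For a union $B$ of $\#B$ consecutive slices, define $A_BG=|B|^{-1}\int_BD_\bx G\dd\bx$, and write $A_a=A_{B_a}$. These operators commute with each other, and $(A_BG)_\bx=A_B(G_\bx)$. By \eqref{eq:GNZ}, the adjoint is
\begin{equation}\label{eq:adjoint}
A_B^*X=\frac1{|B|}\sum_{\bx\in\omega\cap B}\frac{X}{\pi_\bx}(\omega\setminus\bx)-X=X\sigma_B-\frac1{|B|}\sum_{\bx\in\omega\cap B}\frac{D_\bx X}{\pi_\bx}(\omega\setminus\bx),
\end{equation}
where $\sigma_B=A_B^*1$. By \eqref{eq:sum}, $A_B^*$ preserves bounds $X\prec\theta$. The function $\sigma_B$ is an average of centred local functions, so $\sigma_B\prec(\#B)^{-1/2}$. Hence
\begin{equation}\label{eq:gain}
X\prec\theta,\quad D_\bx X\prec\theta'\quad\Longrightarrow\quad A_B^*X\prec\theta\,(\#B)^{-1/2}+\theta' .
\end{equation}

\begin{lemma}\label{lem:step}
Let $X\prec1$ be local at $a$. Then
\[
\Cov(X,G)=\E[m\,A_aG]+\E\int y_\bx\cdot G_\bx\dd\bx+\E[SG].
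\]
Here $m$ is local at $a$, the vector $y_\bx$ vanishes outside boundedly many slices around $B_a$, both are bounded by $CL^{C\kappa}$, and $S\prec L^{-A}$ for every $A$.
\end{lemma}

\begin{proof}
Truncating $X$ at height $L^{C\kappa}$ produces an error of the type $S$, so we may assume that $X$ is bounded by $L^{C\kappa}$. Let $B$ be the block of slices on which $X$ depends, enlarged by one slice on each side. Put $X'(\omega)=(\cJ X)(\omega\cap B)$. By Lemma~\ref{lem:poisson}, $|X'-\cJ X|\le Ce^{-cL^\kappa}|\omega|$. So $X-\E X+\cG X'$ is again of the type $S$.

By \eqref{eq:dirichlet}, it remains to treat $\E\int g_\bx D_\bx G\dd\bx$ with $g_\bx=\pi_\bx D_\bx X'$. This function is local, bounded by $CL^{C\kappa}$, and supported in $\bx\in B$. Let $m=\int g_\bx\dd\bx$. For each $\omega$, the function $g-m\mathbf 1_{B_a}/|B_a|$ has integral zero. Integrating one coordinate at a time, we write it as $-\operatorname{div}y$, with $y$ supported in $B$ and bounded by $CL^{C\kappa}$. An integration by parts concludes the proof.
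\end{proof}

\subsection{Proof of Proposition~\ref{prop:BG}}

Apply Lemma~\ref{lem:step} to $F_a$. Then apply it to the resulting coefficient $m$, with the test function $A_aG$. In the error terms of the second application, move $A_a$ to the other side using $A_a^*$. Summing over $a$ gives
\begin{equation}\label{eq:twostep}
\Cov(F,G)=\sum_a\beta_a\E[A_aG]+\sum_a\E[m_aA_a^2G]+\text{flux}+\E[SG].
\end{equation}
The numbers $\beta_a$ and the functions $m_a$ are bounded by $CL^{C\kappa}$, each $m_a$ is local at $a$, and $S\prec L^{-A}$ for every $A$. For a block $B$ of consecutive slices, let $\beta_B=\sum_{B_a\subset B}\beta_a$ and $m_B=\sum_{B_a\subset B}m_a$.

\medskip\noindent\emph{Bounds on $\beta_B$ and $m_B$.} Let $\zeta$ be a smooth function of the first coordinate, with bounded gradient, that equals $1$ on $B$ and $0$ beyond the adjacent slices. Let $G=\sn(\zeta)-\E\sn(\zeta)\prec(\#B)^{1/2}$.

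For $j=1,2$, the number $\Cov(F_a,G^j)$ is a joint cumulant of $F_a$ and $j$ copies of $\sn(\zeta)$. By Lemma~\ref{lem:gas}(a), up to $O(L^{-\infty})$ it equals $\partial_\mu^j\E^\mu F_a|_{\mu=0}$ if $B_a$ is well inside $B$, and zero if $B_a$ is well outside. It is $\prec1$ for the boundedly many other $a$. The hypotheses therefore give
\[
\Cov(F,G)\prec1,\qquad\Cov(F,G^2)\prec(\#B)^{1/2}.
\]
We compare with \eqref{eq:twostep}. If $\zeta_a$ is the average of $\zeta$ on $B_a$, then $A_aG=\zeta_a$, $A_a^2G=0$ and $A_a^2G^2=2\zeta_a^2$, while $\E A_aG^2$ is the average of $\zeta^2$ on $B_a$. The gradient of $\zeta$ is supported in two slices, so the flux is $\prec1$ for $G$ and $\prec(\#B)^{1/2}$ for $G^2$. We conclude that $\beta_B\prec1$ and $\E m_B\prec(\#B)^{1/2}$. With Lemma~\ref{lem:gas}(c),
\begin{equation}\label{eq:mB}
\beta_B\prec1,\qquad m_B\prec(\#B)^{1/2},\qquad D_\bx m_B\prec1 .
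\end{equation}

\medskip\noindent\emph{Analysis of the first sum.} By \eqref{eq:mB}, the function $\sum_a\beta_a(\mathbf 1_{B_a}/|B_a|-1/|\Lambda|)$ has a periodic primitive in the first coordinate that is $\prec1$. So the first sum in \eqref{eq:twostep} is a flux plus $\beta_\Lambda\E[\sigma_\Lambda G]$, and $\beta_\Lambda\sigma_\Lambda\prec L^{-1/2}$.

\medskip\noindent\emph{Analysis of the second sum.} Let $B$ be a dyadic block of slices and $B'$ its parent. Then $(A_B-A_{B'})G=\int y^B_\bx\cdot G_\bx\dd\bx$, where $y^B$ is deterministic, supported in $B'$ and bounded by $1$. Hence
\[
\E\big[m_B(A_B^2-A_{B'}^2)G\big]=\E\int\big((A_B+A_{B'})^*m_B\big)\,y^B_\bx\cdot G_\bx\dd\bx .
\]
By \eqref{eq:gain} and \eqref{eq:mB}, the coefficient is $\prec1$. Each $\bx$ lies in $O(\log L)$ parents, so the sum over all dyadic blocks is a flux. This sum telescopes, and it leaves $\E[m_\Lambda A_\Lambda^2G]=\E[SG]$ with $S=A_\Lambda^*X$ and $X=A_\Lambda^*m_\Lambda\prec1$.

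Consider the last expression in \eqref{eq:adjoint} for $X$. Adding a particle changes $m_\Lambda$ by $\prec1$. It changes $\sigma_\Lambda$ and the normalised sum by $\prec L^{-1}$, because only the terms in boundedly many slices are affected. Hence $D_\bx X\prec L^{-1/2}$, and \eqref{eq:gain} gives $S\prec L^{-1/2}$. \qed

\section{The adiabatic correction: proof of Proposition~\ref{prop:adiabatic}}\label{sec:adiabatic}

Let $\|g\|_+^2=\|\nabla g\|_2^2+\eta\|g\|_2^2$, and let $\|\cdot\|_-$ be the dual norm. By \eqref{eq:res1},
\[
\|\chi\|_+=\|r\|_-\le C\eps\eta^{-1/2},\qquad\text{hence}\qquad\|\chi\|_2\le C\eps/\eta .
\]
The operator $\eta(M+\eta)^{-1}$ is Markovian, so $\|\chi\|_4\le\|r\|_4$ is polynomially bounded. If $X\prec L^{1/2}$, then $|X|\le\eta$ outside an event of probability $O(L^{-\infty})$, and thus $\|X\chi\|_2\le C\eps+o(1)$. This applies to $X=R-\fm$ and to $X=I$. Since $M\chi-r=-\eta\chi$, it remains to prove that $\|\cD\chi\|_2\le C\eps+o(1)$.

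\medskip\noindent\emph{Differentiating the resolvent.} We use Lagrangian coordinates along the flow of $v$, in which $\cD=\partial_t$. The metric defining $|\nabla g|^2$ then has a bounded logarithmic time derivative, and that of the density of $\nu_N$ is $I$. Differentiating the weak form of $(M+\eta)\chi=r$ gives
\begin{equation}\label{eq:Dchi}
\|\cD\chi\|_+\le\|\cD r+Ir\|_-+\|(C+|I|)\nabla\chi\|_2+\eta^{1/2}\|I\chi\|_2 .
\end{equation}
Let $\psi=(|I|-\eta)_+$. Testing the equation for $\chi$ with $\psi^2\bar\chi$ yields
\[
\|\psi\nabla\chi\|_2^2\le2\int\psi^2|r||\chi|\dd\nu_N+4\int|\nabla\psi|^2|\chi|^2\dd\nu_N=O(L^{-\infty}).
\]
Indeed, $\psi$ and $\nabla\psi$ are polynomially bounded and vanish outside an event of probability $O(L^{-\infty})$. The last two terms in \eqref{eq:Dchi} are therefore at most $(C\eps+o(1))\eta^{1/2}$.

\medskip\noindent\emph{Analysis of $\|\cD r+Ir\|_-$.} We have no information on the time derivative of $Y$, so we interpolate between \eqref{eq:res1} and \eqref{eq:res2}. Fix $t$ and define, at this time,
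\[
\theta=\vartheta\Big(\sum_{j\le2}\varpi^{-2j-2}|\cD^jI|^2\Big),\qquad g=(M+\eta)^{-1}\theta(\cD r+Ir).
\]
By \eqref{eq:I}, $\theta=1$ outside an event of probability $O(L^{-\infty})$. Both $|\nabla\theta|$ and $\|g\|_4$ are polynomially bounded. Hence $\|g\nabla\theta\|_2=O(L^{-\infty})$ and $\|\cD r+Ir\|_-\le\|g\|_++O(L^{-\infty})$.

Freeze $\theta$ and $g$ in Lagrangian coordinates. For $t'\in[0,T]$ with $|t'-t|\le1/\eta$, put
\[
\phi(t')=\int r_{t'}\,\theta\bar g\dd\nu_{N,t'},\qquad\text{so that}\qquad\phi'(t)=\|g\|_+^2 .
\]
Note that $N^2\le\varpi^4$. On the support of $\theta$, Taylor's formula and \eqref{eq:I} give $|\cD^jI_{t'}|\le C_j\varpi^{j+1}$ for every $j$. Since $\varpi\ll\eta$, the ratio of the densities at times $t'$ and $t$ lies in $[\frac12,2]$ on that set. Therefore, by \eqref{eq:res1} and \eqref{eq:res2},
\[
|\phi|\le C\eps\eta^{-1/2}\big(\|g\|_++O(L^{-\infty})\big),\qquad|\phi^{(j)}|\le C_{j,\eps}L^{C_0}\varpi^j\|g\|_+ .
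\]
On an interval of length $1/\eta$ we have the Landau--Kolmogorov inequality
\[
\sup|\phi'|\le C_j\eta\big(\sup|\phi|+\eta^{-j}\sup|\phi^{(j)}|\big).
\]
Choose an absolute $j$ with $L^{C_0}(\varpi/\eta)^j\le L^{-1}$. We obtain $\|g\|_+\le C\eps\eta^{1/2}+o(1)$, with $C$ independent of $\eps$. Inserting this in \eqref{eq:Dchi} gives $\|\cD\chi\|_2\le\eta^{-1/2}\|\cD\chi\|_+\le C\eps+o(1)$. \qed

\appendix

\section{Properties of the classical gas}\label{app:gas}

The proofs below rest on \eqref{eq:GNZ} and Lemma~\ref{lem:poisson}, which hold for every activity bounded by $z_*$.

\begin{proof}[Proof of Lemma~\ref{lem:gas}]
(a) By \eqref{eq:GNZ}, the $n$-th factorial moment of $|\omega\cap B|$ is at most $(z_*|B|)^n$. This gives the exponential moments. By \eqref{eq:cov}, the covariance bound holds with supremum norms. The version with fourth moments follows by truncating $F$ and $G$ at $e^{cr/4}$ times their $L^4$-norms.

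A consequence is that joint cumulants of functions as in (b) decay exponentially in the diameter of their set of centres. To see this, split the centres into two groups whose distance is comparable to the diameter, and factorise all moments.

(b) Interpolate linearly between the profile $\lambda$ and the constant $\lambda(x)$. The derivative of $\partial_\mu^j\E^\mu F$ along this path is the joint cumulant of $F$, of $j$ copies of $|\omega|$, and of $\sn(\lambda-\lambda(x))$. It is $O(L^{-1})$.

Next, at constant activity, multiply the activity outside a ball of radius $r$ around $\bx$ by $\theta\in(0,1]$. The $\theta$-derivative of $\E F$ is $\theta^{-1}$ times the covariance of $F$ with the number of particles outside the ball. For bounded $F$ it is $O(e^{-cr})$, by \eqref{eq:cov}. After truncating $F$ we conclude that $\E F$ is within $O(e^{-cr})$ of its value in the ball with empty boundary condition. So $\langle F\rangle_\lambda$ exists. Taking $r=\ell/3$, we see that it differs from the value on $\Lambda$ by $O(e^{-c\ell})=O(L^{-\infty})$. All $\mu$-derivatives are cumulants, and they are bounded uniformly in the volume. By interpolation, the limit is smooth and the derivatives converge at such a rate as well.

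(c) Expand the $2k$-th moment of the centred sum. By (a), a term containing an isolated factor is $O(L^{-\infty})$. There are $O(n^k)$ other terms.

Taking the expectation of \eqref{eq:virial} for an arbitrary smooth profile and using (b), we get $\partial_xP=\rho\,\partial_x\lambda$. Thus $P'=\rho$. Finally, \eqref{eq:GNZ} gives
\begin{equation}\label{eq:sigma}
\E\sigma_\Lambda^2=|\Lambda|^{-2}\Big(\int_\Lambda\E\pi_\bx^{-1}\dd\bx+|\Lambda|\int(f^{-2}-1)\Big)\le\frac C{|\Lambda|},
\end{equation}
as well as $\E\sigma_\Lambda=0$ and $\E[\sigma_\Lambda|\omega|]=1$. So the variance of $|\omega|$ is at least $|\Lambda|/C$, which shows that $\rho'>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clt}]
Under $\nu$, the cumulants of $\xi(\zeta)$ of order $j\ge3$ are $O(|\Lambda|^{1-j/2})$. By Lemma~\ref{lem:gas}, the mean tends to $0$, and for smooth real $\zeta$ the variance tends to $\int\rho'\zeta^2$. So $\xi$ converges under $\nu$ to white noise of variance $\rho'$.

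To pass to $\nu_n$, let $X$ be a function, let $\mathbf 1_n=\mathbf 1(|\omega|=n)$, and put $a_n=\E[X\mathbf 1_n]$. The identity $\E[\sigma_\Lambda X\mathbf 1_n]=\E[A_\Lambda(X\mathbf 1_n)]$ reads
\begin{equation}\label{eq:an}
a_n-a_{n-1}=\E[(A_\Lambda X)\mathbf 1_{n-1}]-\E[\sigma_\Lambda X\mathbf 1_n].
\end{equation}
For $X=1$, summation and \eqref{eq:sigma} give $\nu(|\omega|=n)\le C|\Lambda|^{-1/2}$. Now suppose that $|X|\le C$ and $|A_\Lambda X|\le C|\Lambda|^{-1/2}$. By \eqref{eq:an} and the Cauchy--Schwarz inequality, $|\Lambda|^{1/2}a_n$ varies by at most $C\delta^{1/2}$ over a window of length $\delta|\Lambda|^{1/2}$. Thus, for $n=N+O(1)$,
\[
|\Lambda|^{1/2}a_n=\E\big[X\,\delta^{-1}k(\xi(1)/\delta)\big]+O(\delta^{1/2})+o(1).
\]
Take for $X$ a bounded Lipschitz function of finitely many $\xi(\zeta)$, let $L\to\infty$, and then let $\delta\to0$. This gives the first two claims. The choice $X=gf_\bx f_\by$ gives \eqref{eq:factor}, because the expectation on the right factorises in the limit, by \eqref{eq:cov} and Lemma~\ref{lem:gas}(b).

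For \eqref{eq:subgauss}, first let $\|\zeta\|_\infty\le c|\Lambda|^{1/2}$ and $X=e^{\xi(\zeta)}$. The tilted activities stay below $z_*$, so the variance bound gives $\E X^2\le Ce^{C\|\zeta\|_\infty^2}$. Also $|A_\Lambda X|\le C\|\zeta\|_\infty|\Lambda|^{-1/2}X$. Summing \eqref{eq:an} gives $|\Lambda|^{1/2}a_n\le Ce^{C\|\zeta\|_\infty^2}$, as required. For larger $\zeta$ we use $|\xi(\zeta)|\le C|\Lambda|^{1/2}\|\zeta\|_\infty$, which holds when $|\omega|=n$.
\end{proof}

\section{Properties of the Riccati equation}\label{app:riccati}

\begin{proof}[Proof of Lemma~\ref{lem:riccati}]
We identify kernels with operators on $L^2(\T)$, and write ${}^{\sf T}$ for the transpose. Consider the self-adjoint elliptic operators
\[
\sh=-\rho'^{-1/2}\partial_x\,\rho\,\partial_x\,\rho'^{-1/2}-\tfrac\ui2(v\partial_x+\partial_xv),\qquad\sk=\sh+\Re\cc .
\]
Their coefficients are smooth, so they generate unitary propagators that preserve $C^\infty$. By \eqref{eq:EK}, $(\partial_t+v\partial_x)\log\rho'=(\sd'-1)\partial_xv$. Also $\Im\cc=-\frac12\sd'\partial_xv$. Hence, with $\tilde q=\sqrt{\rho'}q\sqrt{\rho'}$,
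\[
\sqrt{\rho'}\,\cR(q)\sqrt{\rho'}=-\ui\partial_t\tilde q+(\sh-\ui\Im\cc)\tilde q+\tilde q(\sh^{\sf T}-\ui\Im\cc)-\tilde q(\sh+\sh^{\sf T})\tilde q+\cc .
\]
The substitution $\tilde q=\Sigma(1+\Sigma)^{-1}$ removes the derivatives from the quadratic term:
\begin{equation}\label{eq:siegel}
(1+\Sigma)\sqrt{\rho'}\,\cR(q)\sqrt{\rho'}(1+\Sigma)=-\ui\partial_t\Sigma+\sk\Sigma+\Sigma\sk^{\sf T}+\cc+\Sigma\bar\cc\Sigma .
\end{equation}

\medskip\noindent\emph{Existence.} Let $q^{\rm s}=\frac12(\alpha(x)+\alpha(y))\Gamma(x-y)$ and $\Sigma^{\rm s}=\sqrt{\rho'}q^{\rm s}\sqrt{\rho'}$. By the choice of $\alpha$, the operator $\mathcal F=-\ui\partial_t\Sigma^{\rm s}+\sk\Sigma^{\rm s}+\Sigma^{\rm s}\sk^{\sf T}+\cc$ has a bounded kernel, continuous in time. For $\Sigma=\Sigma^{\rm s}+\Sigma^{\rm r}$, the vanishing of \eqref{eq:siegel} reads
\begin{equation}\label{eq:mild}
\ui\partial_t\Sigma^{\rm r}=\sk\Sigma^{\rm r}+\Sigma^{\rm r}\sk^{\sf T}+\mathcal F+\Sigma\bar\cc\Sigma .
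\end{equation}
The contraction principle gives a unique local mild solution with $\Sigma(0)=0$, in the space of Hilbert--Schmidt operators with symmetric kernel.

Let $U$ be the invertible solution of $\ui\partial_tU=-(\sk^{\sf T}+\bar\cc\Sigma)U$ with $U(0)=1$, and let $V=\Sigma U$. Then $\ui\partial_tV=\sk V+\cc U$ in the mild sense, and it follows that $U^*U-V^*V=1$. Thus $1-\Sigma^*\Sigma=(UU^*)^{-1}$. This gives $\|\Sigma\|\le1$, hence $\|U\|\le e^{Ct}$, and hence $\|\Sigma\|\le1-c$. By \eqref{eq:mild}, the Hilbert--Schmidt norm of $\Sigma$ grows at most exponentially, so the solution exists on $[0,T]$. We define $q$ from this $\Sigma$. Then
\[
\tfrac12-\Re\tilde q=\tfrac12(1+\Sigma^*)^{-1}(1-\Sigma^*\Sigma)(1+\Sigma)^{-1}\ge c' >0.
\]

\medskip\noindent\emph{Approximation.} In \eqref{eq:mild}, replace the initial datum and the forcing $\mathcal F+\Sigma\bar\cc\Sigma$ by smooth symmetric kernels that are close to them in $L^2$, uniformly in time. Solving this linear equation, we obtain $\Sigma_1$ close to $\Sigma$ in $L^2$ such that $\Sigma_1-\Sigma^{\rm s}$ is smooth and the right-hand side of \eqref{eq:siegel} is small in $L^2$. The corresponding kernel $q_1$ is close to $q$, and $\cR(q_1)$ is small.

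Now $\tilde q_1=\Sigma_1-\Sigma_1(1+\Sigma_1)^{-1}\Sigma_1$. The operator $\partial_x^2\Sigma_1$ is bounded and $\Sigma_1$ is Hilbert--Schmidt. Hence $q_1-q^{\rm s}$ belongs to $C([0,T];H^2(\T^2))\cap C^1([0,T];L^2(\T^2))$. The map $q^{\rm reg}\mapsto\cR(q^{\rm s}+q^{\rm reg})$ is continuous from this space to $C([0,T];L^2)$. A smooth approximation of $q_1-q^{\rm s}$ therefore gives $q^\eps$.
\end{proof}

\end{document}
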